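\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\FS}{FS}
\DeclareMathOperator{\MA}{MA}
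\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[Kempf filtrations and optimal degenerations]{Kempf Filtrations and Optimal Degenerations of Polarized Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $K$-unstable polarized manifold $(X,L)$ has two kinds of worst degenerations. One is Kempf's one-parameter subgroup for the Chow point of the embedding by $|kL|$. The other is the $L^2$-optimal destabilizer for $K$-stability. We prove that the former converge to the latter as $k\to\infty$, with no assumption besides smoothness. This solves a quantization problem of Yao. We also show that Kempf's test configurations asymptotically attain Donaldson's supremum of normalized Futaki invariants, uniformly among manifolds with a given Hilbert polynomial. The proof uses the Frobenius morphism to compare Chow weights with Futaki invariants, two quantities that Yotsutani and Zhou compared on toric manifolds. As applications, $K$-semistability can be tested equivariantly for any group of automorphisms, and Donaldson's supremum is Zariski upper semicontinuous. The convergence fails for orbifolds.
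\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The Yau--Tian--Donaldson correspondence, whose uniform version is now a theorem \cite{BJ25,DZ25,Tr26}, relates constant scalar curvature K\"ahler (cscK) metrics on a polarized manifold $(X,L)$ to $K$-stability. This notion is modelled on the Chow stability of the embeddings by $|kL|$ for large $k$. On the stable side the link is a theorem of Donaldson \cite{D01}: if $\Aut(X,L)$ is finite, a cscK metric is the limit of the balanced metrics of these embeddings. In this paper we prove the corresponding statement on the unstable side.

An unstable point in Geometric Invariant Theory has an essentially unique worst one-parameter subgroup \cite{Ke78}. For a sheaf, viewed in a Quot scheme of large level, it recovers the Harder--Narasimhan filtration \cite{GSZ15}. For manifolds, Donaldson \cite{D02,D05} proposed that the role of this filtration be played by the degeneration with the most negative $L^2$-normalized Futaki invariant. Sz\'ekelyhidi \cite{Sz08} constructed it on toric varieties as a convex function. Xia \cite{Xia21} constructed it in general as a geodesic ray, which comes from a non-Archimedean metric by a theorem of Li \cite{Li22}.

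Let $n=\dim X\geq1$, $V=L^n$ and $R_k=H^0(X,kL)$, and let $h$ be the Hilbert polynomial. We always take $k$ so large that $kL$ is very ample and $\dim R_k=h(k)$. A \emph{filtration} $\lambda$ of $R_k$ is given by a basis $(s_i)$ and real weights $(\lambda_i)$, through $\lambda(\sum a_is_i)=\min_{a_i\neq0}\lambda_i$. Put
\[
E_k(\lambda)=\frac1{h(k)}\sum_i\frac{\lambda_i}k,\qquad
\|\lambda\|^2=\frac1{h(k)}\sum_i\Big(\frac{\lambda_i}k\Big)^2 .
\]
Let $\cH$ be the space of test configurations, viewed as non-Archimedean metrics, and let $\cE^1$ be its finite energy completion. They carry the Monge--Amp\`ere energy $E$, the entropy $H$, the $L^2$-norm $\|\cdot\|$ and the Mabuchi functional $M$ (see Section \ref{sec:prelim}). When the central fibre is reduced, $M$ is the Donaldson--Futaki invariant. A filtration with rational weights generates an element $\FS(\lambda)\in\cH$, and its normalized \emph{Chow weight} is
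\[
\cQ_k(\lambda)=2k\big(E(\FS(\lambda))-E_k(\lambda)\big).
\]
The two kinds of instability are measured by
\[
\mu_k=\max\Big\{0,\ \sup_{\lambda\ne0}\frac{-\cQ_k(\lambda)}{\|\lambda\|}\Big\},\qquad
\mu=\max\Big\{0,\ \sup_{0\neq\phi\in\cH}\frac{-M(\phi)}{\|\phi\|}\Big\}.
\]
Thus $\mu=\mu(X,L)$ is Donaldson's lower bound for the Calabi functional \cite{D05}, and $\mu=0$ means that $(X,L)$ is $K$-semistable. To fix the scale of the optimizers we use
\[
G_k(\lambda)=\cQ_k(\lambda)+\tfrac12\|\lambda\|^2,\qquad G(\phi)=M(\phi)+\tfrac12\|\phi\|^2 .
\]
By homogeneity, $\inf G_k=-\mu_k^2/2$ and $\inf_{\cH}G=-\mu^2/2$.

\begin{definition}
The \emph{Kempf filtration} $\kappa_k$ is the minimizer of $G_k$. It is unique and rational (Section \ref{sec:chow}), and we call $\Phi_k=\FS(\kappa_k)$ the \emph{Kempf test configuration}. An \emph{optimal destabilizer} is a minimizer of $G$ on $\cE^1$.
\end{definition}

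The following problem was raised by Yao \cite{Yao25}, who described a route to it under additional hypotheses. The toric case is studied by Li, Sheng and Yao \cite{LSY26}.

\begin{problem}\label{prob}
Do the Kempf filtrations of a $K$-unstable polarized manifold converge to its optimal destabilizer?
\end{problem}

We answer it in full. Below, $d_2$ is the $L^2$-distance on $\cH$, $d_{2,k}$ is the $L^2$-distance between filtrations of $R_k$, and $\lambda_k(\psi)$ is the filtration of $R_k$ induced by $\psi\in\cH$.

\begin{theorem}\label{thm:main}
Let $(X,L)$ be a smooth complex polarized variety. It has a unique optimal destabilizer $\phi_*$, and the following hold as $k\to\infty$ through all integers.
\begin{enumerate}
\item $\mu_k\to\mu$.
\item The sequence $(\Phi_k)$ is $d_2$-Cauchy and converges to $\phi_*$ in $\cE^1$. The filtrations themselves converge, in the sense that
\[
\lim_{l\to\infty}\limsup_{k\to\infty}d_{2,k}\big(\kappa_k,\lambda_k(\Phi_l)\big)=0.
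\]
\item The distribution of the weights of $\kappa_k/k$ converges to the Duistermaat--Heckman measure of $\phi_*$ in the quadratic Wasserstein distance.
\item $M(\Phi_k)\to M(\phi_*)=-\mu^2$ and $\|\Phi_k\|\to\|\phi_*\|=\mu$. In particular, if $\mu>0$ then $-M(\Phi_k)/\|\Phi_k\|\to\mu$.
\end{enumerate}
\end{theorem}

The existence and uniqueness of $\phi_*$ are essentially known, by \cite{Xia21,Li22} and the slope formula of \cite{BJ25}. What is new is the convergence. For a single manifold, (1) would also follow from Donaldson's estimates together with the equality of $\mu$ and the infimum of the Calabi functional; on that equality see \cite{D05,Xia21,His26}. Our proof does not use it and involves no K\"ahler metric. For this reason it works in families. Let $\cP_h$ be the class of smooth polarized varieties with Hilbert polynomial $h$.

\begin{theorem}\label{thm:uniform}
The convergence in {\rm(1)}, {\rm(3)} and in the first sentence of {\rm(4)} is uniform on $\cP_h$.
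\end{theorem}

\begin{corollary}\label{cor:usc}
In a smooth polarized family over a variety, $\mu$ is upper semicontinuous for the Zariski topology. The set $\mu(\cP_h)$ contains no strictly increasing infinite sequence.
\end{corollary}

Part (4) provides canonical destabilizing test configurations.

\begin{corollary}\label{cor:equiv}
If $(X,L)$ is not $K$-semistable, it has a normal test configuration with negative Donaldson--Futaki invariant which is equivariant for the whole group $\Aut(X,L)$ and is defined over any given field of definition of $(X,L)$.
\end{corollary}

For Fano varieties this is due to Zhuang \cite{Zh21}. For general polarizations, Tian and Zhang \cite{TZ26} recently proved equivariance under reductive groups.

Chow weights are also compared with Futaki invariants in the work of Yotsutani and Zhou \cite{YZ19}, which builds on \cite{Ono13,RT07}. On a toric manifold with polytope $\Delta$, they use the Chow polytope to write the Chow weight of a concave function $g$ as an integral minus a lattice sum. In our normalization this reads
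\begin{equation}\label{eq:toric}
\cQ_k=2k\Big(\frac1{\Vol(\Delta)}\int_\Delta g\,dx-\frac1{h(k)}\sum_{a\in\Delta\cap\frac1k\Z^n}g(a)\Big).
\end{equation}
By expanding the sum for fixed $g$, they show that the extremal correction at level $k$ tends to the extremal vector field, and that the relative Chow weight tends to the relative Futaki invariant.

For Problem \ref{prob} we need one half of this expansion when $g$ varies with $k$ and there is no polytope. We use an Euler characteristic, which is analogous to the lattice sum, and the Frobenius pull-back after reduction modulo $p$, which is analogous to the refinement of $\Z^n$ to $\frac1p\Z^n$. Counting the sections gained in this pull-back gives our basic estimate. Put $\gamma=1/(2^nn)$.

\begin{theorem}\label{thm:entropy}
There are $C,k_0$ depending only on $h$ such that for $(X,L)\in\cP_h$, $k\geq k_0$, and every rational filtration $\lambda$ of $R_k$ with nonpositive weights,
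\[
\cQ_k(\lambda)\geq\gamma\,H(\FS(\lambda))-C\,|E_k(\lambda)|.
\]
\end{theorem}

This use of Frobenius is a global form of the Hilbert--Kunz proof of Lech's inequality for regular rings (see \cite{Hu96}). The connection between Lech's inequality and Chow stability goes back to Mumford \cite{Mu77}. Discrepancies are bounded by means of derivatives also in \cite{Tr26}, for a different purpose.

Section \ref{sec:prelim} collects the results that we quote. Theorem \ref{thm:entropy} is proved in Section \ref{sec:frob}. In Section \ref{sec:conv} we sharpen it and prove the other results above. Section \ref{sec:ex} treats relative stability, toric manifolds and a singular counterexample.

\section{Preliminaries}\label{sec:prelim}

\subsection{Test configurations and non-Archimedean metrics}

We follow \cite{BHJ17,BJ22,BJI,BJII}. A \emph{model} is a normal projective $\C^*$-variety $\pi:\cY\to\PP^1$, equivariantly identified with $X\times\PP^1$ away from the fibre $\cY_0=\{t=0\}$. We write $\cY^\circ=\pi^{-1}(\mathbb A^1)$, and call a divisor \emph{vertical} if it is supported in $\cY_0$. A model is \emph{snc} if it is smooth, dominates $X\times\PP^1$, and $\cY_0$ has simple normal crossing support. Pull-backs are omitted from the notation.

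A vertical $\Q$-Cartier divisor $D$ defines a \emph{model function} $f_D$ on the Berkovich space of $X$. Its value at a valuation $v$ is the value on $D$ of the $\C^*$-invariant extension of $v$ with $v(t)=1$. The space $\cH$ consists of those $\phi=f_D$ for which $\cL_\phi=L+D$ is $\pi$-semiample. For a filtration,
\[
\FS(\lambda)(v)=k^{-1}\max_i\,(\lambda_i-v(s_i)).
\]
Let $\bar S=-nV^{-1}K_X\cdot L^{n-1}$, so that $h(k)=\frac{Vk^n}{n!}\big(1+\frac{\bar S}{2k}+O(k^{-2})\big)$. For an snc model put $K^{\log}_{\cY}=K_{\cY/\PP^1}+\cY_{0,\rm red}-\cY_0$ and
\[
E(\phi)=\frac{\cL_\phi^{n+1}}{(n+1)V},\qquad
M_{\cY}(\phi)=\frac{K^{\log}_{\cY}\cdot\cL_\phi^n}{V}+\bar S E(\phi),\qquad M=\sup_{\cY}M_{\cY}.
\]
The probability measure $\MA(\phi)$ is defined by $\int f_D\MA(\phi)=V^{-1}D\cdot\cL_\phi^n$. The model functions $A_{\cY}\geq 0$ of $K^{\log}_{\cY}-K_X$ increase to the log discrepancy $A$. The entropy is
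\[
H(\phi)=\int A\,\MA(\phi)=M(\phi)-M_{X\times\PP^1}(\phi).
\]
The functional $M$ is invariant under adding constants. The functionals $E,H,M$ are homogeneous for the scaling $(a\cdot\phi)(v)=a\phi(v/a)$, which is base change when $a$ is an integer. For sufficiently divisible $a$, the normal ample test configuration of $a\cdot\phi$ has reduced central fibre.

Any two filtrations of $R_k$ have a common adapted basis. In such a basis put $d_{p,k}(\lambda,\lambda')^p=h(k)^{-1}\sum|(\lambda_i-\lambda'_i)/k|^p$ for $p=1,2$. These are metrics. Let $g_\lambda:(0,1)\to\R$ be the quantile function of the numbers $\lambda_i/k$. Then $\|g_\lambda-g_{\lambda'}\|_{L^p}\leq d_{p,k}(\lambda,\lambda')$. For $\psi\in\cH$ define
\[
\lambda_k(\psi)(s)=\inf_v\,(v(s)+k\psi(v)),\qquad\text{so that}\quad\FS(\lambda_k(\psi))\leq\psi.
\]
We use the following standard facts.

\begin{enumerate}
\item[(F1)] $g_{\lambda_k(\psi)}$ converges in $L^2$ to the quantile function $g_\psi$ of the Duistermaat--Heckman measure. It is monotone in $\psi$, with $\int g_\psi=E(\psi)$ and $\sup g_\psi=\sup\psi$. By definition $\|\psi\|=\|g_\psi\|_{L^2}$. If $\sup\psi=0$, then $\|\psi\|^2\geq(1+\delta_n)E(\psi)^2$ with $\delta_n>0$ depending only on $n$ \cite[Theorem 7.9]{BHJ17}.
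\item[(F2)] The limits $d_p(\psi,\psi')=\lim d_{p,k}(\lambda_k(\psi),\lambda_k(\psi'))$, over sufficiently divisible $k$, are metrics on $\cH$. The $d_1$-completion is the space $\cE^1$ of decreasing limits of elements of $\cH$ with $E$ bounded below. If $\phi\leq\psi$, then $d_1(\phi,\psi)=E(\psi)-E(\phi)$. The objects $E$, $\MA$, $M_{\cY}$ and $g_\phi\in L^1$ extend continuously to $\cE^1$, and the formulas for $M$ and $H$ remain valid. Hence $G$ is lower semicontinuous.
\item[(F3)] On $\cE^1$ we have
\[
\int(\psi-\phi)\MA(\psi)\leq E(\psi)-E(\phi)\leq\int(\psi-\phi)\MA(\phi).
\]
If $\phi\leq0$, then $\int\phi\MA(\phi)\geq(n+1)E(\phi)$.
\item[(F4)] Let $D$ be a vertical $\Q$-divisor on an snc model $\cY$, and let $u$ be the plurisubharmonic envelope of $f_D$. Then $\MA(u)$ is supported on the valuations of the components of $\cY_0$, where $A=A_{\cY}$, and $u=f_D$ on its support. The elements $u_m\in\cH$ obtained by blowing up the relative base ideals of $m(L+D)$, for sufficiently divisible $m$, converge uniformly to $u$ \cite{BFJ15,BJ22}.
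\end{enumerate}

We also need one recent theorem.

\begin{theorem}[Trusiani {\cite[Corollary A and the paragraph following it]{Tr26}}]\label{thm:tru}
In {\rm(F4)}, $H(u_m)\to H(u)$.
\end{theorem}

The envelopes in the next proof are those of the log discrepancy models of \cite{DZ25}.

\begin{lemma}\label{lem:reg}
If $\phi\in\cE^1$ and $G(\phi)<\infty$, there are $\psi_i\in\cH$ with $\psi_i\to\phi$ and $G(\psi_i)\to G(\phi)$. In particular $\inf_{\cE^1}G=-\mu^2/2$.
\end{lemma}

\begin{proof}
For rational $\e>0$, choose $\psi\in\cH$ with $\psi\geq\phi$, $\sup\psi\leq\sup\phi+1$ and $\int(\psi-\phi)\MA(\phi)\leq\e^2$. Choose an snc model $\cY$ on which $\cL_\psi$ is defined, and let $u\geq\psi$ be the envelope of $\psi+\e A_{\cY}$. By (F3) and (F4),
\[
\e H(u)=\int(u-\psi)\MA(u)\leq E(u)-E(\phi)\leq\int(u-\phi)\MA(\phi)\leq\e^2+\e H(\phi).
\]
So $u\to\phi$ and $\limsup M(u)\leq M(\phi)$ as $\e\to0$. Suprema are attained at the trivial valuation, where $A_{\cY}=0$. Hence $g_\phi\leq g_u\leq\sup\phi+1$, and $\|u\|\to\|\phi\|$ by dominated convergence. Thus $G(u)\to G(\phi)$. Finally $G(u_m)\to G(u)$ by (F4) and Theorem \ref{thm:tru}.
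\end{proof}

\subsection{Chow polytopes and Kempf filtrations}\label{sec:chow}

Let $\Ch(\mathbf s)\subset\R^{h(k)}$ be the weight polytope of the Chow form of $X$ in a basis $\mathbf s$ of $R_k$. For filtrations adapted to $\mathbf s$ we have \cite{Mu77,KSZ92}
\begin{equation}\label{eq:polytope}
(n+1)k^{n+1}V\,E(\FS(\lambda))=\max\{\langle\lambda,x\rangle: x\in\Ch(\mathbf s)\}.
\end{equation}
So $\cQ_k$ is a convex, rational, piecewise linear function of the weights. Only finitely many polytopes occur as $\mathbf s$ varies. Hence $G_k$ attains its minimum at a rational filtration $\kappa_k$. Convexity in a common basis gives
\begin{equation}\label{eq:convex}
G_k(\lambda)\geq G_k(\kappa_k)+\tfrac12d_{2,k}(\lambda,\kappa_k)^2
\end{equation}
for every $\lambda$, so $\kappa_k$ is unique. This is Kempf's argument \cite{Ke78}. By translating and scaling the weights, we find
\begin{equation}\label{eq:kempf}
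E_k(\kappa_k)=0,\qquad\|\kappa_k\|=\mu_k,\qquad\cQ_k(\kappa_k)=-\mu_k^2.
\end{equation}

The expansion for a fixed test configuration is well known; compare \cite{RT07} and \cite[Section 3]{YZ19}.

\begin{lemma}\label{lem:upper}
For $\psi\in\cH$ we have $E_k(\lambda_k(\psi))=E(\psi)-M(\psi)/2k+O(k^{-2})$. Hence $\limsup G_k(\lambda_k(\psi))\leq G(\psi)$.
\end{lemma}

\begin{proof}
After scaling, the normal ample test configuration $(\cX,\cL)$ of $\psi$ has reduced central fibre, and $\cL$ is an integral Weil divisor class. Then $\pi_*\cO(k\cL)=\bigoplus\cO_{\PP^1}(\lambda_i)$, where the $\lambda_i$ are the weights of $\lambda_k(\psi)$. Serre vanishing and Riemann--Roch on the normal variety $\cX$ give
\[
\sum(\lambda_i+1)=\frac{k^{n+1}\cL^{n+1}}{(n+1)!}-\frac{k^nK_{\cX}\cdot\cL^n}{2\,n!}+O(k^{n-1}).
\]
This is the first claim. The second follows from $\FS(\lambda_k(\psi))\leq\psi$ and (F1).
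\end{proof}

\subsection{Generic limits}\label{sec:limits}

We use ultraproducts as in \cite{dFM09}. Fix a nonprincipal ultrafilter on $\mathbb N$. The expressions $\lim_j$ and ``almost all $j$'' refer to it. The ultrapower $\mathbb K$ of $\C$ is abstractly isomorphic to $\C$, so everything above applies over $\mathbb K$.

By Matsusaka's theorem, the members of $\cP_h$ are the fibres of a family over a scheme of finite type. A sequence of closed points of such a scheme defines a $\mathbb K$-point. So a sequence $(X_j,L_j)\in\cP_h$ defines a smooth polarized variety $(X_\infty,L_\infty)$ over $\mathbb K$. Likewise, for fixed $l$, subspaces of $H^0(X_j,lL_j)$ define a subspace of $H^0(X_\infty,lL_\infty)$.

Conversely, finitely many models, sheaves and maps over $X_\infty$ are defined over a finitely generated $\C$-algebra $B\subset\mathbb K$. Representing its generators by sequences gives closed points $b_j\in\operatorname{Spec}B$ for almost all $j$. Almost all of them lie in any given dense open set. Specializing at $b_j$ gives objects over $X_j$ with the same smoothness, positivity, inclusions and intersection numbers. Serre vanishing holds for them with bounds independent of $j$.

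In particular, $\psi\in\cH(X_\infty)$ gives $\psi_j\in\cH(X_j)$ with the same $E$, $M$ and $g$. For almost all $j$, the filtrations $\lambda_k(\psi_j)$ and $\lambda_k(\psi)$ have the same weights for all $k$ beyond a bound independent of $j$. To see this, apply generic flatness to the sheaves $\cO(k\cL)$ of Lemma \ref{lem:upper}, which are finite in number up to twists by a Cartier multiple of $\cL$. Therefore, if $k_j\to\infty$,
\begin{equation}\label{eq:upper}
\lim_jG_{k_j}(\lambda_{k_j}(\psi_j))\leq G(\psi),\qquad \lim_j g_{\lambda_{k_j}(\psi_j)}=g_\psi\ \text{ in }L^2.
\end{equation}

\section{Reduction of Chow weights modulo $p$}\label{sec:frob}

Let $\cY$ be an snc model. For a coherent sheaf $\mathcal G$ on $\cY$ put $\chi_0(\mathcal G)=\chi(\PP^1,\pi_*\mathcal G)$. If $\cA\subset\cB$ agree outside $\cY_0$, then
\begin{equation}\label{eq:colength}
\chi_0(\cB)-\chi_0(\cA)=\dim H^0(\cY^\circ,\cB)/H^0(\cY^\circ,\cA).
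\end{equation}
Let $\lambda$ be a rational filtration of $R_k$ with nonpositive weights. Let $\cA_\lambda\subset\cO_{\cY}(kL)$ be generated on $\cY^\circ$ by the sections $t^{\lceil-\lambda_i\rceil}s_i$, and equal to $\cO(kL)$ outside $\cY_0$. Then
\begin{equation}\label{eq:sum}
\chi_0(\cA_\lambda)\geq\sum(1-\lceil-\lambda_i\rceil)\geq k\,h(k)E_k(\lambda).
\end{equation}

Fix a very ample line bundle $N_0$ on $\cY$. A line bundle $N=mL+D$, with $D$ effective and vertical, is called \emph{admissible} if it is globally generated and both $N$ and $N-K_{\cY}-(n+1)N_0$ are $\pi$-ample. Such bundles exist. On $X\times\PP^1$ we can take $N=mL$ with $m$ depending only on $h$.

\subsection{Frobenius pull-back}

Given finitely many objects over $\C$, we spread them out over a finitely generated subring of $\C$ and pass to geometric fibres over closed points of characteristic $p$. The ring may be enlarged finitely many times. So we may assume that smoothness, normality, reducedness, exactness, intersection numbers and the numbers $\chi_0$ of the given sheaves are preserved. Serre vanishing is uniform over the ring.

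In this subsection $k$ and $\lambda$ are fixed, and $o(1)$ refers to $p\to\infty$. The absolute Frobenius $F$ of the reduction of $\cY$ is flat of degree $p^{n+1}$, and $\chi_0(F^*\mathcal G)=\chi_0(\mathcal G\otimes F_*\cO)$.

\begin{lemma}\label{lem:mono}
Let $N$ be admissible, and let $\cA\subset\cB$ be coherent sheaves which agree outside $\cY_0$. For large $p$,
\[
\chi_0(\cB\otimes N)-\chi_0(\cA\otimes N)\geq p^{-n-1}\big(\chi_0(F^*\cB)-\chi_0(F^*\cA)\big).
\]
\end{lemma}

\begin{proof}
Adding a multiple of $\cY_0$ to $N$ does not change the left side. So we may assume that $N-K_{\cY}-(n+1)N_0$ is ample. By duality,
\[
\mathcal Hom(F_*\cO,N)=F_*\cO\big(K_{\cY}+p(N-K_{\cY})\big).
\]
For large $p$ this sheaf is $0$-regular with respect to $N_0$ by Serre vanishing, hence globally generated. A general map $F_*\cO\to N^{\oplus p^{n+1}}$ is then an isomorphism at the associated points of $\mathcal S=\cB/\cA$. So it stays injective after tensoring with $\mathcal S$. Thus the image of $H^0(\cY^\circ,\cB\otimes F_*\cO)$ in $H^0(\mathcal S\otimes F_*\cO)$ embeds into the sum of $p^{n+1}$ copies of the image of $H^0(\cY^\circ,\cB\otimes N)$ in $H^0(\mathcal S\otimes N)$. Now use \eqref{eq:colength}.
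\end{proof}

The next lemma uses the fact that Frobenius powers of ideals are stable under differentiation.

\begin{lemma}\label{lem:gain}
With $\phi=\FS(\lambda)$ we have
\[
p^{-n-1}\chi_0(F^*\cA_\lambda)\leq\frac{Vk^n}{n!}\Big(kE(\phi)-\frac\gamma2\big(M(\phi)-M_{\cY}(\phi)\big)\Big)+o(1).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: choices in characteristic zero.} Make a base change $t=\tau^d$ such that all $d\lambda_i$ are integers and the normal ample test configuration $\cX$ of $d\cdot\phi$ has reduced central fibre. The relatively ample line bundle $\cM=k\cL_{d\cdot\phi}$ is generated on $\cX^\circ$ by the sections $y_i=\tau^{-d\lambda_i}s_i$.

Let $\Gamma$ be a component of $\cX_0$. At its generic point $\cX\to\PP^1$ is smooth and $\cX\dashrightarrow\cY$ is defined. Call the image of this point the centre of $\Gamma$. The relative logarithmic tangent sheaf of $\cY\to\PP^1$ is locally free with determinant $-K_{\cY}^{\log}$. Choose a frame $\xi_1,\dots,\xi_n$ of it near the centre. These are regular vector fields with $\xi_it=0$, and we extend them by $\xi_i\tau=0$. Let $a_\Gamma$ be the order of the pole of $\xi_1\wedge\dots\wedge\xi_n$ along $\Gamma$. It is the coefficient of $\Gamma$ in $K_{\cX/\PP^1}-K^{\log}_{\cY}$. Hence
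\begin{equation}\label{eq:discrep}
\sum_\Gamma a_\Gamma\,\cM^n\cdot\Gamma=dVk^n\big(M(\phi)-M_{\cY}(\phi)\big).
\end{equation}
If $a_\Gamma>0$, one of the $\xi_i$, say $\xi$, has a pole of order $w_\Gamma\geq a_\Gamma/n$. Then $\tau^{w_\Gamma}\xi$ restricts to a nonzero rational vector field $\bar\xi$ on $\Gamma$.

The $y_i$ define a finite map from $\Gamma$ to projective space, which is generically an immersion. Let $z,z_0$ be general linear combinations of the $y_i$. For each $\Gamma$ with $a_\Gamma>0$, the following then holds at every generic point of $\Gamma\cap\{z=0\}$: the variety $\Gamma$ is smooth, $z_0\neq0$, $\bar\xi$ is regular, and $\bar\xi(z/z_0)\neq0$. Indeed, on a dense open subset of $\Gamma$, passing through a given point tangentially to $\bar\xi$ imposes two conditions on a hyperplane. These properties persist modulo $p$.

\emph{Step 2: two lattices.} Let $\Bbbk$ be the ground field of the reduction, of characteristic $p=2j+1$. Put
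\[
\Lambda=H^0(\cY^\circ,F^*\cA_\lambda)\otimes_{\Bbbk[t]}\Bbbk[\tau],\qquad\Lambda'=H^0(\cX^\circ,p\cM).
\]
Near the centre of any $\Gamma$, an element $s\in\Lambda$ can be written as
\begin{equation}\label{eq:local}
s/z_0^p=\sum b_i\,(y_i/z_0)^p,\qquad b_i\in\cO_{\cY}[\tau].
\end{equation}
Since $\cX$ is normal, $\Lambda\subset\Lambda'$. Comparing the degrees of the corresponding bundles on $\PP^1$, we get
\begin{equation}\label{eq:degrees}
d\,\chi_0(F^*\cA_\lambda)=p^{n+1}\frac{dVk^{n+1}}{n!}E(\phi)-\dim\Lambda'/\Lambda+O(p^n).
\end{equation}

\emph{Step 3: sections outside $\Lambda$.} By Serre vanishing, the sections of $j\cM|_{\cX_0}$ which vanish on all components other than $\Gamma$ lift isomorphically to a subspace $U_\Gamma\subset H^0(\cX^\circ,j\cM)$. It restricts injectively to $\Gamma$, and $\dim U_\Gamma=j^n\cM^n\cdot\Gamma/n!+O(j^{n-1})$. Consider
\[
s=z^jz_0\sum_{a_\Gamma>0}\ \sum_{0\leq l<jw_\Gamma}\tau^l\,u_{\Gamma,l}\in\Lambda',\qquad u_{\Gamma,l}\in U_\Gamma\ \text{not all zero}.
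\]
We claim that $s\notin\Lambda$. Choose $u=u_{\Gamma,l}\neq0$ with $l$ minimal. Then $s/z_0^p=\tau^lf$, where $f$ is regular at the generic point of $\Gamma$ and $f|_\Gamma=(z/z_0)^j\,u/z_0^j$.

The divisor of $u|_\Gamma$ has $j$ times the $\cM$-degree of the reduced divisor of $z|_\Gamma$. So along some component of the latter, $u$ vanishes to order at most $j$. There $f|_\Gamma$ vanishes to an order $b$ with $j\leq b\leq p-1$. Since $b(b-1)\cdots(b-j+1)\neq0$ in $\Bbbk$ and $\bar\xi$ is transversal to this component, $\bar\xi^j(f|_\Gamma)\neq0$. Therefore
\[
\xi^j(s/z_0^p)=\tau^{\,l-jw_\Gamma}(\tau^{w_\Gamma}\xi)^jf
\]
has a pole along $\Gamma$. On the other hand, \eqref{eq:local} would give $\xi^j(s/z_0^p)=\sum\xi^j(b_i)(y_i/z_0)^p$, which is regular along $\Gamma$. This proves the claim.

It follows that
\[
\dim\Lambda'/\Lambda\geq\sum_{a_\Gamma>0}jw_\Gamma\dim U_\Gamma\geq\frac{(p/2)^{n+1}}{n\cdot n!}\sum_\Gamma a_\Gamma\,\cM^n\cdot\Gamma-O(p^n).
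\]
Combine this with \eqref{eq:discrep} and \eqref{eq:degrees}.
\end{proof}

\subsection{The entropy bound}

To remove the twist by $N$ in Lemma \ref{lem:mono} we use a weak form of Macaulay's growth bound. We are now back in characteristic zero. Let $N=mL+D$ be admissible and write $k=am+b$ with $0\leq b<m$. Then $\cA_\lambda\otimes N^{i-a}\subset\cO(bL+iN)$. Put
\[
c(i)=\chi_0(\cO(bL+iN))-\chi_0(\cA_\lambda\otimes N^{i-a}),\qquad c'(i)=c(i)-c(i-1).
\]

\begin{lemma}\label{lem:growth}
There are $i_0$ and $C$, independent of $k$ and $\lambda$ and uniform when $(\cY,L,N)$ varies in a bounded family, such that for $i>i_0$,
\[
c(i+1)\leq(1+C/i)\,c(i),\qquad 0\leq c'(i+1)\leq(1+C/i)\,c'(i).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:colength}, $c$ is the Hilbert function of the graded module
\[
Q=\bigoplus_{i\geq i_0}H^0(\cY^\circ,bL+iN)/H^0(\cY^\circ,\cA_\lambda\otimes N^{i-a})
\]
over $\operatorname{Sym}H^0(\cY,N)=\C[x_1,\dots,x_r]$. By Serre vanishing we may choose $i_0$ so that the module of numerators is generated in degree $i_0$. Then so is $Q$. A general $x\in H^0(\cY,N)$ avoids the associated points of the quotient sheaf, so it is a nonzerodivisor on $Q$. Hence $c'$ is the Hilbert function of $Q/xQ$ in degrees $>i_0$.

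It remains to show that a finitely generated graded module $Q'$ generated in degree $0$ satisfies $(l+1)\dim Q'_{l+1}\leq(l+r)\dim Q'_l$. Take a basis of standard monomials $x^\alpha e$ for a term order. It is closed under division by variables. Let each standard monomial $x^\alpha e$ of degree $l+1$ give weight $\alpha_q$ to $x^\alpha e/x_q$, for $q=1,\dots,r$. It gives $l+1$ in total, while each monomial of degree $l$ receives at most $l+r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
Take $\cY=X\times\PP^1$, $N=mL$ and $\cB=\cO(kL)$, and let $\phi=\FS(\lambda)$. Note that $\chi_0(F^*\cB)=O(p^n)$. Lemmas \ref{lem:mono} and \ref{lem:gain}, with $p\to\infty$, give
\[
c(a+1)\geq\frac{Vk^n}{n!}\Big(-kE(\phi)+\frac\gamma2H(\phi)\Big).
\]
By \eqref{eq:sum}, $c(a)\leq h(k)(1-kE_k(\lambda))$. So Lemma \ref{lem:growth} gives, with $C$ depending only on $h$,
\[
(1+C/k)\big(1-kE_k(\lambda)\big)\geq-kE(\phi)+\tfrac\gamma2H(\phi).
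\]
Apply this to $T\lambda$, divide by $T$, and let $T\to\infty$. We obtain
\begin{equation}\label{eq:crude}
(1+C/k)\,|E_k(\lambda)|\geq|E(\phi)|+\frac{\gamma}{2k}H(\phi),
\end{equation}
which is the theorem.
\end{proof}

\begin{corollary}\label{cor:L2}
Under the same assumptions, $\|\FS(\lambda)\|^2\leq(1+C/k)\|\lambda\|^2$.
\end{corollary}

\begin{proof}
For rational $x\geq0$, let $\lambda'$ have weights $\min(\lambda_i+kx,0)$. Then $\FS(\lambda')\leq\min(\phi+x,0)$. So (F1) and \eqref{eq:crude} give
\[
\int_0^1(-g_\phi-x)_+\leq|E(\FS(\lambda'))|\leq(1+C/k)\int_0^1(-g_\lambda-x)_+ .
\]
Integrate over $x\geq0$.
\end{proof}

\section{Convergence of Kempf filtrations}\label{sec:conv}

Throughout this section $(X_j,L_j)$ is a sequence in $\cP_h$ with generic limit $(X_\infty,L_\infty)$.

\subsection{Sequences of bounded entropy}

\begin{lemma}\label{lem:holder}
Let $P$ be a line bundle on an snc model $\cY$ of $X$. For $\phi\leq\psi\leq0$ in $\cH$,
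\[
|P\cdot(\cL_\psi^n-\cL_\phi^n)|\leq C\,(E(\psi)-E(\phi))^{1/2}.
\]
Here $C$ is uniform when $(\cY,L,P)$ varies in a bounded family and $E(\phi)$ is bounded.
\end{lemma}

\begin{proof}
Choose an admissible $N=mL+D$ with $N\pm P$ both $\pi$-nef. The divisors $Z=\cL_\psi-\cL_\phi$ and $Z'=N-m\cL_\phi$ are vertical and effective. Put $\delta=\cL_\psi^{n+1}-\cL_\phi^{n+1}$. The number to be estimated is the sum of the $Z\cdot P\cdot\Theta$ with $\Theta=\cL_\psi^i\cdot\cL_\phi^{n-1-i}$, and
\[
|Z\cdot P\cdot\Theta|\leq Z\cdot N\cdot\Theta=m\,Z\cdot\cL_\phi\cdot\Theta+Z\cdot Z'\cdot\Theta.
\]
We have $-Z^2\cdot\Theta\leq Z\cdot\cL_\phi\cdot\Theta\leq\delta$. Intersection numbers of $\pi$-nef classes are monotone in their vertical parts, so
\[
-Z'^2\cdot\Theta\leq m\,Z'\cdot\cL_\phi\cdot\Theta\leq m\,D\cdot\cL_\phi\cdot\Theta-m^2\cL_\phi^{n+1}.
\]
This is bounded, because $D$ is at most a fixed multiple of $\cY_0$. The intersection form defined by $\Theta$ is negative semidefinite on vertical divisors \cite[Lemma 6.14]{BHJ17}. So $|Z\cdot Z'\cdot\Theta|\leq C\delta^{1/2}$ by Cauchy--Schwarz. As $\delta$ is bounded, the lemma follows.
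\end{proof}

The next lemma uses approximation by multiplier ideals, as in \cite{BBJ21}.

\begin{lemma}\label{lem:compact}
Let $\phi_j\in\cH(X_j)$ satisfy $\sup\phi_j=0$, with $E(\phi_j)$ and $H(\phi_j)$ bounded. For $\beta=1,2,4,\dots$ there are $\psi_\beta\in\cH(X_\infty)$, decreasing to some $u\in\cE^1(X_\infty)$, whose specializations satisfy
\begin{equation}\label{eq:approx}
\phi_j\leq\psi_{\beta,j}\leq0,\qquad E(\psi_{\beta,j})-E(\phi_j)\leq C/\beta
\end{equation}
for almost all $j$. Moreover $E(u)=\lim_jE(\phi_j)$ and $\|u\|\leq\lim_j\|\phi_j\|$, and $M_{\cY}(u)=\lim_jM_{\cY_j}(\phi_j)$ for every snc model $\cY$ of $X_\infty$.
\end{lemma}

\begin{proof}
For a $\C^*$-invariant ideal $\mathfrak a$ on $X_j\times\mathbb A^1$ containing a power of $t$, write $\log|\mathfrak a|(v)=-v(\mathfrak a)$. Then $\phi_j=r^{-1}\log|\mathfrak a|$ for some $r$ and some $\mathfrak a$ with $\mathfrak a\otimes rL_j$ globally generated. Let $\mathfrak b_{\beta,j}$ be the multiplier ideal $\mathcal J(\mathfrak a^{\beta/r})$.

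By Nadel vanishing and Castelnuovo--Mumford regularity \cite{La04}, $\mathfrak b_{\beta,j}\otimes(\beta+m)L_j$ is globally generated for some $m$ depending only on $h$. We may assume that $(\beta+m)L_j$ is very ample. So $\psi_{\beta,j}=(\beta+m)^{-1}\log|\mathfrak b_{\beta,j}|$ lies in $\cH$. The definition of multiplier ideals and subadditivity give
\[
\beta\phi_j\leq\log|\mathfrak b_{\beta,j}|\leq\beta\phi_j+A+1,\qquad\mathfrak b_{2\beta,j}\subset\mathfrak b_{\beta,j}^2,
\]
the inequalities being on divisorial valuations. Hence $\phi_j\leq\psi_{2\beta,j}\leq\psi_{\beta,j}\leq0$. By (F3),
\[
E(\psi_{\beta,j})-E(\phi_j)\leq\frac{H(\phi_j)+1+m(n+1)|E(\phi_j)|}{\beta+m},
\]
which proves \eqref{eq:approx}.

Suppose that $t^{T-1}\notin\mathfrak b_{\beta,j}$. By invariance, $\mathfrak b_{\beta,j}\subset(\mathfrak m_x,t^T)$ for some $x\in X_j$. The latter ideal has multiplicity $T$, so monotonicity of $E$ gives
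\[
E(\phi_j)\leq-\frac{T}{(n+1)V(\beta+m)^{n+1}}.
\]
Thus $T$ is bounded in terms of $\beta$. So $\mathfrak b_{\beta,j}$ is determined by a bounded number of subspaces of $H^0(X_j,(\beta+m)L_j)$. Their generic limits define $\psi_\beta$.

The $\psi_\beta$ decrease and have bounded energy, so they converge to some $u\in\cE^1$. The claims on $E$ and $M_{\cY}$ follow from \eqref{eq:approx}, Lemma \ref{lem:holder} and (F2). Finally $g_{\phi_j}\leq g_{\psi_\beta}\leq0$ for almost all $j$, so $\|u\|=\lim_\beta\|\psi_\beta\|\leq\lim_j\|\phi_j\|$.
\end{proof}

\subsection{The sharp lower bound for Chow weights}

\begin{proposition}\label{prop:sharp}
Let $k_j\to\infty$. Let $\lambda_j$ be rational filtrations of $H^0(X_j,k_jL_j)$ with largest weight $0$, such that $E_{k_j}(\lambda_j)$ is bounded and $\cQ_{k_j}(\lambda_j)\leq0$. Put $\phi_j=\FS(\lambda_j)$. For every $\e>0$ there is $u\in\cE^1(X_\infty)$ such that
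\[
E(u)=\lim_jE(\phi_j),\qquad\|u\|\leq\lim_j\|\phi_j\|,\qquad M(u)\leq\lim_jM(\phi_j),
\]
\[
\lim_j\cQ_{k_j}(\lambda_j)\geq(1-\gamma)M(u)+\gamma\lim_jM(\phi_j)-\e.
\]
\end{proposition}

\begin{proof}
All terms except $\e$ are homogeneous. Replacing $\lambda_j$ by $T\lambda_j$ with $T$ large, we see that it suffices to treat $\e=2$. By Theorem \ref{thm:entropy}, $\cQ_{k_j}(\lambda_j)$, $E(\phi_j)$ and $H(\phi_j)$ are bounded. Let $u$ be given by Lemma \ref{lem:compact}. Since $M=\sup M_{\cY}$, the first three claims hold.

Fix an snc model $\cY$ of $X_\infty$ and an admissible $N=mL+D$ on it. We specialize them to $X_j$, drop the index $j$, and write $\cA=\cA_\lambda$ and $\cL=\cL_\phi$. Now $o(1)$ refers to $\lim_j$, and constants are independent of $j$. It is enough to prove
\begin{equation}\label{eq:goal}
\cQ_k(\lambda)\geq(1-\gamma)M_{\cY}(\phi)+\gamma M(\phi)-2-o(1),
\end{equation}
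because we can then pass to the limit and take the supremum over $\cY$. Note that $E_k(\lambda)=E(\phi)+O(1/k)$. Also $N\cdot\cL^n$ is bounded, by Lemma \ref{lem:holder} with $\psi=0$.

\emph{Step 1.} We show that
\begin{equation}\label{eq:step1}
\chi_0(\cA\otimes N)-\chi_0(\cA)\geq\frac{k^n}{n!}\big(N\cdot\cL^n-o(1)\big).
\end{equation}
Let $0<\eta\leq1/(4m)$ and $l=\lfloor\eta k\rfloor$. By Lemma \ref{lem:growth}, $c'(a+1)\leq(1+C\eta)c'(i)$ for $a-l<i\leq a$. Hence
\[
c'(a+1)\leq(1+C\eta)\,\frac{c(a)-c(a-l)}l .
\]
By \eqref{eq:sum}, $c(a)=O(k^{n+1})$. So the case $\eta=1/(4m)$ shows that $c'(a+1)=O(k^n)$. For large $i$, $\chi_0(\cO(bL+iN))$ is one of finitely many polynomials in $i$ of degree at most $n+1$. It follows that
\begin{equation}\label{eq:difference}
\chi_0(\cA\otimes N)-\chi_0(\cA)\geq\frac{\chi_0(\cA)-\chi_0(\cA\otimes N^{-l})}l-C\eta k^n .
\end{equation}

Put $k'=k-lm$. The sheaf $\cA\otimes N^{-l}\subset\cO(k'L)$ is $\C^*$-invariant. So its direct image is $\bigoplus\cO_{\PP^1}(\lambda_i')$ for a filtration $\lambda'$ of $R_{k'}$ with nonpositive weights, and $k'\FS(\lambda')\leq k\phi-lf_D$. By (F3),
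\[
k'E(\FS(\lambda'))\leq k'E(\phi)+lV^{-1}(m\cL-N)\cdot\cL^n .
\]
The right side is $O(k)$. By \eqref{eq:crude}, the same upper bound therefore holds for $k'E_{k'}(\lambda')$ up to $O(1)$. Since $\chi_0(\cA\otimes N^{-l})=h(k')(1+k'E_{k'}(\lambda'))$, we get
\begin{align*}
\chi_0(\cA\otimes N^{-l})&\leq\frac{k'^{\,n+1}\cL^{n+1}}{(n+1)!}+\frac{l\,k'^{\,n}}{n!}(m\cL-N)\cdot\cL^n+O(k^n)\\
&=\frac{k^{n+1}\cL^{n+1}}{(n+1)!}-\frac{l\,k^n}{n!}N\cdot\cL^n+O(\eta^2k^{n+1}+k^n).
\end{align*}
By \eqref{eq:sum}, $\chi_0(\cA)\geq k^{n+1}\cL^{n+1}/(n+1)!-O(k^n)$. Insert both bounds in \eqref{eq:difference}. As $\eta$ is arbitrary, \eqref{eq:step1} follows.

\emph{Step 2.} We construct a sheaf $\cB\supset\cA$ to which Riemann--Roch applies. Put $P=N-\frac12K_{\cY}$ and fix $\eta>0$. By \eqref{eq:approx} and Lemma \ref{lem:holder}, there is $\beta$ with $|P\cdot(\cL^n_{\psi_\beta}-\cL^n)|\leq\eta/2$ for almost all $j$. Choose an snc model $\nu:\cY'\to\cY$ of $X_\infty$ on which $\cL_{\psi_\beta}$ is defined. Take a convex combination of $\psi_\beta$ with a nonnegative model function whose line bundle is $\pi$-ample on $\cY'$. In this way we get $\psi\geq\psi_\beta$ such that $\cL_\psi$ is $\pi$-ample on $\cY'$ and
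\begin{equation}\label{eq:close}
|P\cdot(\cL_\psi^n-\cL^n)|\leq\eta .
\end{equation}
Specialize $\cY'$ and $\psi$ to $X_j$, and put $\cB=\nu_*\cO(\lceil k\cL_\psi\rceil)$, where the vertical part is rounded up. Since $\phi\leq\psi$, we have $\cA\subset\cB$.

By Serre vanishing, the higher direct images of $\cO(\lceil k\cL_\psi\rceil)$ under $\nu$ and of $\cB\otimes N$ under $\pi$ vanish for large $k$. Moreover, for any fixed $r$ and large $k$, a twist of $\cB$ by a line bundle from $\PP^1$ is $(-r)$-regular with respect to $N_0$. These bounds on $k$ are independent of $j$. By \cite[Corollary 3.2]{Ar04}, a $(-r)$-regular sheaf has a left resolution whose $i$-th term is a sum of copies of $(r-iR)N_0$, with $R$ depending only on $(\cY,N_0)$. Take $r>(n+1)R$, so that the terms with $i\leq n+1$ are sums of ample line bundles.

Now fix $j$ and reduce modulo $p$. Since $F^*$ is exact, this resolution and Serre vanishing give $R^i\pi_*F^*\cB=0$ for $i>0$ and large $p$. Hence
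\[
\chi_0(F^*\cB)=\chi(\cY,F^*\cB)=\sum_ip^i\int_{\cY}\ch_i(\cB)\td_{n+1-i}(\cY).
\]
By Grothendieck--Riemann--Roch for $\nu$,
\begin{equation}\label{eq:step2}
\begin{split}
\chi_0(\cB\otimes N)-\lim_{p\to\infty}\frac{\chi_0(F^*\cB)}{p^{n+1}}
&=\int_{\cY'}e^{\lceil k\cL_\psi\rceil}\td(\cY')\,\nu^*\big(e^N-\td(\cY)^{-1}\big)\\
&=\frac{k^n}{n!}P\cdot\cL_\psi^n+O(k^{n-1}).
\end{split}
\end{equation}
The implied constant depends on $\cY'$ and $\psi$, but not on $j$.

\emph{Step 3.} For fixed $j$, apply Lemmas \ref{lem:mono} and \ref{lem:gain} to $\cA\subset\cB$ and let $p\to\infty$. Use \eqref{eq:close} and \eqref{eq:step2}, and recall that $\eta$ is arbitrary. We get
\[
\chi_0(\cA\otimes N)\leq\frac{Vk^n}{n!}\Big(kE(\phi)-\frac\gamma2\big(M(\phi)-M_{\cY}(\phi)\big)+\frac{P\cdot\cL^n}V+o(1)\Big).
\]
Together with \eqref{eq:sum} and \eqref{eq:step1}, this gives
\[
kE_k(\lambda)+\frac{\bar S}2E(\phi)\leq kE(\phi)-\frac\gamma2\big(M(\phi)-M_{\cY}(\phi)\big)-\frac{K_{\cY}\cdot\cL^n}{2V}+o(1).
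\]
Since $K_{\cY}\cdot\cL^n\geq K_{\cY}^{\log}\cdot\cL^n-2V$, we obtain \eqref{eq:goal}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proposition}\label{prop:limit}
Let $k_j\to\infty$, and let $\kappa_{k_j}$, $\Phi_{k_j}$, $\mu_{k_j}$ refer to $(X_j,L_j)$. Put $\mu_\infty=\mu(X_\infty,L_\infty)$. Then
\[
\lim_j\mu_{k_j}=\lim_j\|\Phi_{k_j}\|=\mu_\infty,\qquad\lim_jM(\Phi_{k_j})=-\mu_\infty^2 .
\]
Moreover $\lim_jg_{\kappa_{k_j}}$ exists in $L^2$ and depends only on $(X_\infty,L_\infty)$.
\end{proposition}

\begin{proof}
We drop the index $j$. Let $ke\geq0$ be the largest weight of $\kappa_k$. Put $\lambda=\kappa_k-ke$ and $\phi=\FS(\lambda)=\Phi_k-e$. By \eqref{eq:kempf},
\[
E_k(\lambda)=-e,\qquad\|\lambda\|^2=\mu_k^2+e^2,\qquad E(\phi)=-e-\mu_k^2/2k .
\]
Theorem \ref{thm:entropy} gives $\mu_k^2\leq Ce$. By (F1) and Corollary \ref{cor:L2},
\begin{equation}\label{eq:norms}
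(1+\delta_n)e^2\leq\|\phi\|^2\leq(1+C/k)(\mu_k^2+e^2).
\end{equation}
So $e\leq C'\mu_k$ for large $k$. Hence $e$ and $\mu_k$ are bounded, and Proposition \ref{prop:sharp} applies.

Put $x=\lim_j\mu_k$, $y=\lim_j\|\Phi_k\|$ and $z=\lim_jG(\Phi_k)$. The variance $\|\phi\|^2-E(\phi)^2$ is translation invariant, and $E(\Phi_k)\to0$. So this variance tends to $y^2$, and \eqref{eq:norms} gives $y\leq x$. Take $u$ from Proposition \ref{prop:sharp} and put $u'=u-E(u)$. Then $\|u'\|\leq y$. By Lemma \ref{lem:reg},
\[
z\geq G(u')\geq-\mu_\infty^2/2 .
\]
The last inequality of Proposition \ref{prop:sharp} gives
\[
-\tfrac12x^2=\lim_j\cQ_k(\lambda)+\tfrac12x^2\geq(1-\gamma)G(u')+\gamma z+\tfrac12(x^2-y^2)-\e .
\]
As $\e$ is arbitrary,
\[
\tfrac12(\mu_\infty^2-x^2)\geq\gamma\big(z+\tfrac12\mu_\infty^2\big)+\tfrac12(x^2-y^2).
\]
Both terms on the right are nonnegative. The left side is nonpositive by \eqref{eq:upper}, since $\kappa_k$ minimizes $G_k$. Therefore $x=y=\mu_\infty$ and $z=-\mu_\infty^2/2$. This proves the first claim.

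For $\psi\in\cH(X_\infty)$, \eqref{eq:convex} and \eqref{eq:upper} now give
\begin{equation}\label{eq:quantile}
\lim_j\|g_{\kappa_k}-g_\psi\|_{L^2}^2\leq2G(\psi)+\mu_\infty^2 .
\end{equation}
So $g_\psi$ converges in $L^2$ along any minimizing sequence of $G$ in $\cH(X_\infty)$, and its limit is $\lim_jg_{\kappa_k}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $(X_j,L_j)=(X,L)$, so that $X_\infty=X_{\mathbb K}$. Test configurations extend from $X$ to $X_\infty$, and specialize back, with the same invariants. Hence $\mu_\infty=\mu$. Proposition \ref{prop:limit} holds for every sequence $k_j\to\infty$. It follows that $\mu_k\to\mu$, $\|\Phi_k\|\to\mu$ and $M(\Phi_k)\to-\mu^2$ in the ordinary sense. In particular $(\Phi_k)$ is a minimizing sequence for $G$.

For $\psi\in\cH$ put $\e(\psi)=(2G(\psi)+\mu^2)^{1/2}$. By \eqref{eq:convex} and Lemma \ref{lem:upper},
\begin{equation}\label{eq:distance}
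\limsup_{k\to\infty}d_{2,k}(\kappa_k,\lambda_k(\psi))\leq\e(\psi).
\end{equation}
Hence $d_1(\psi,\psi')\leq d_2(\psi,\psi')\leq\e(\psi)+\e(\psi')$. So all minimizing sequences in $\cH$ are $d_2$-Cauchy and have the same limit $\phi_*\in\cE^1$. By lower semicontinuity and Lemma \ref{lem:reg}, $\phi_*$ minimizes $G$ on $\cE^1$ and is the only minimizer. Together with \eqref{eq:distance} for $\psi=\Phi_l$, this proves (2).

The functions $g_{\Phi_l}$ are Cauchy in $L^2$ and tend to $g_{\phi_*}$ in $L^1$, hence in $L^2$. So $\|\phi_*\|=\mu$ and $M(\phi_*)=-\mu^2$, which completes (4). By \eqref{eq:distance} and (F1) we also get $g_{\kappa_k}\to g_{\phi_*}$ in $L^2$, which is (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Let $I_k(X)=(\mu_k,M(\Phi_k),\|\Phi_k\|,g_{\kappa_k})\in\R^3\times L^2$, and let $I(X)$ be its limit. If the convergence is not uniform, there are $\e>0$, $(X_j,L_j)\in\cP_h$ and $k_j\to\infty$ with $|I_{k_j}(X_j)-I(X_j)|\geq2\e$. Choose $k_j'\geq j$ with $|I_{k'_j}(X_j)-I(X_j)|\leq\e$. By Proposition \ref{prop:limit}, $I_{k_j}(X_j)$ and $I_{k_j'}(X_j)$ have the same limit along the ultrafilter. This is a contradiction.
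\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:usc}]
Up to a constant factor, $\mu_k$ is Kempf's measure of instability of the Chow point. This is Zariski upper semicontinuous \cite{He79}, and a uniform limit of upper semicontinuous functions is upper semicontinuous. A strictly increasing sequence of values $a_i\in\mu(\cP_h)$ would give a strictly decreasing sequence of closed sets $\{\mu\geq a_i\}$ in the base of a family of finite type containing $\cP_h$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:equiv}]
By Theorem \ref{thm:main}(4), $M(\Phi_k)<0$ for large $k$. By uniqueness, $\kappa_k$ is invariant under $\Aut(X,L)$. If $(X,L)$ is defined over $\mathbb F\subset\C$, then $\kappa_k$ is also invariant under $\Aut(\C/\mathbb F)$, hence defined over $\mathbb F$. The normalized test configuration generated by $d\kappa_k$ inherits both properties. For sufficiently divisible $d$ its central fibre is reduced, so its Donaldson--Futaki invariant is $dM(\Phi_k)<0$.
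\end{proof}

\section{Examples}\label{sec:ex}

We make no claim that $\phi_*$ is a test configuration in general. We first describe when it is given by the extremal vector field, and then show that smoothness is needed.

\subsection{Relative stability and toric manifolds}

Let $T\subset\Aut(X,L)$ be a maximal torus. Let $\xi\in\cH$ be the product configuration of the extremal vector field. It is normalized by $E(\xi)=0$ and by $M(\zeta)+\langle\zeta,\xi\rangle=0$ for all product configurations $\zeta$ coming from $T$, where $\langle\cdot,\cdot\rangle$ is the $L^2$ product. Following \cite{Sz07}, $(X,L)$ is \emph{relatively $K$-semistable} if $M(\psi)+\langle\psi,\xi\rangle\geq0$ for all $T$-equivariant $\psi\in\cH$.

\begin{proposition}\label{prop:relative}
The following are equivalent:
\begin{enumerate}
\item[(a)] $(X,L)$ is relatively $K$-semistable;
\item[(b)] $\mu_k\to\|\xi\|$;
\item[(c)] $d_{2,k}(\kappa_k,\lambda_k(\xi))\to0$.
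\end{enumerate}
\end{proposition}

\begin{proof}
Twisting by $\xi$ is a bijection $\psi\mapsto\psi_\xi$ of the $T$-equivariant part of $\cH$. It adds the weights of $\xi$ to those of $\psi$, so
\[
G(\psi_\xi)=G(\xi)+M(\psi)+\langle\psi,\xi\rangle+\tfrac12\|\psi\|^2,\qquad G(\xi)=-\tfrac12\|\xi\|^2 .
\]
By scaling $\psi$, we see that (a) holds exactly when $\xi$ minimizes $G$ among equivariant elements. The $\Phi_k$ are equivariant and form a minimizing sequence in $\cH$. So (a) is equivalent to $\mu=\|\xi\|$, which is (b). Then (c) follows from \eqref{eq:distance}. Conversely, (c) implies (b) by (F1).
\end{proof}

If $X$ is toric, $\kappa_k$ is adapted to the monomial basis. By \eqref{eq:polytope}, the point of the Chow polytope nearest to the origin is
\[
\frac{(n+1)k^nV}{h(k)}\Big((1,\dots,1)-\frac{\kappa_k}{2k^2}\Big).
\]
Proposition \ref{prop:relative} says that relative $K$-semistability is equivalent to the convergence of $\kappa_k/k$ to the extremal affine function $\theta_\Delta$, in mean square on $\Delta\cap\frac1k\Z^n$. The coefficient $-\frac12$ above is the limit found in \cite[Section 3]{YZ19} under the hypothesis of asymptotic relative Chow semistability. For the toric Fano threefold $\mathcal E_4$ that hypothesis fails, although it is relatively $K$-stable \cite[Section 5]{YZ19}. So for infinitely many $k$ its Kempf filtration is not generated by the extremal vector field, and yet it converges to it.

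\subsection{Orbifolds}

The numbers $\mu_k$ and $\mu$ make sense for normal varieties. Let $X$ be a normal surface with a point $x$ of multiplicity $e\geq7$. Give weight $0$ to the sections vanishing at $x$, and weight $-1$ to one further section. The ideal $(\mathfrak m_x,t)$ has multiplicity $e$, so
\[
E(\FS(\lambda))=-\frac e{3k^3V},\qquad E_k(\lambda)=-\frac1{k\,h(k)},\qquad\|\lambda\|=\frac1{k\sqrt{h(k)}} .
\]
It follows that
\[
\liminf_{k\to\infty}\mu_k\geq\frac{e-6}3\sqrt{\frac2V}>0 .
\]
There are $K$-stable polarized surfaces with quotient singularities of multiplicity at least $7$ \cite{Od12}, and for them $\mu=0$. So Theorem \ref{thm:main} fails for orbifolds.

\begin{thebibliography}{99}

\bibitem{Ar04} D. Arapura, \emph{Frobenius amplitude and strong vanishing theorems for vector bundles}, Duke Math. J. \textbf{121} (2004), 231--267.

\bibitem{BBJ21} R. Berman, S. Boucksom and M. Jonsson, \emph{A variational approach to the Yau--Tian--Donaldson conjecture}, J. Amer. Math. Soc. \textbf{34} (2021), 605--652.

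\bibitem{BFJ15} S. Boucksom, C. Favre and M. Jonsson, \emph{Solution to a non-Archimedean Monge--Amp\`ere equation}, J. Amer. Math. Soc. \textbf{28} (2015), 617--667.

\bibitem{BHJ17} S. Boucksom, T. Hisamoto and M. Jonsson, \emph{Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs}, Ann. Inst. Fourier \textbf{67} (2017), 743--841.

\bibitem{BJ22} S. Boucksom and M. Jonsson, \emph{Global pluripotential theory over a trivially valued field}, Ann. Fac. Sci. Toulouse Math. \textbf{31} (2022), 647--836.

\bibitem{BJI} S. Boucksom and M. Jonsson, \emph{A non-Archimedean approach to K-stability, I: Metric geometry of spaces of test configurations and valuations}, arXiv:2107.11221.

\bibitem{BJII} S. Boucksom and M. Jonsson, \emph{A non-Archimedean approach to K-stability, II: Divisorial stability and openness}, J. Reine Angew. Math. \textbf{805} (2023), 1--53.

\bibitem{BJ25} S. Boucksom and M. Jonsson, \emph{On the Yau--Tian--Donaldson conjecture for weighted cscK metrics}, preprint, 2025.

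\bibitem{DZ25} T. Darvas and K. Zhang, \emph{A YTD correspondence for constant scalar curvature metrics}, arXiv:2509.15173.

\bibitem{dFM09} T. de Fernex and M. Musta\c{t}\u{a}, \emph{Limits of log canonical thresholds}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 491--515.

\bibitem{D01} S. K. Donaldson, \emph{Scalar curvature and projective embeddings, I}, J. Differential Geom. \textbf{59} (2001), 479--522.

\bibitem{D02} S. K. Donaldson, \emph{Scalar curvature and stability of toric varieties}, J. Differential Geom. \textbf{62} (2002), 289--349.

\bibitem{D05} S. K. Donaldson, \emph{Lower bounds on the Calabi functional}, J. Differential Geom. \textbf{70} (2005), 453--472.

\bibitem{GSZ15} T. G\'omez, I. Sols and A. Zamora, \emph{A GIT interpretation of the Harder--Narasimhan filtration}, Rev. Mat. Complut. \textbf{28} (2015), 169--190.

\bibitem{He79} W. Hesselink, \emph{Desingularizations of varieties of nullforms}, Invent. Math. \textbf{55} (1979), 141--163.

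\bibitem{His26} T. Hisamoto, \emph{Lower bound of the Calabi functional and non-Archimedean K-energy}, arXiv:2611.11938.

\bibitem{Hu96} C. Huneke, \emph{Tight closure and its applications}, CBMS Regional Conference Series \textbf{88}, Amer. Math. Soc., 1996.

\bibitem{KSZ92} M. Kapranov, B. Sturmfels and A. Zelevinsky, \emph{Chow polytopes and general resultants}, Duke Math. J. \textbf{67} (1992), 189--218.

\bibitem{Ke78} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. \textbf{108} (1978), 299--316.

\bibitem{La04} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem{Li22} C. Li, \emph{Geodesic rays and stability in the cscK problem}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022), 1529--1574.

\bibitem{LSY26} C. Li, L. Sheng and Y. Yao, \emph{K-unstable toric varieties and secondary polytopes}, arXiv:2610.05179.

\bibitem{Mu77} D. Mumford, \emph{Stability of projective varieties}, Enseign. Math. \textbf{23} (1977), 39--110.

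\bibitem{Od12} Y. Odaka, \emph{The Calabi conjecture and K-stability}, Int. Math. Res. Not. (2012), 2272--2288.

\bibitem{Ono13} H. Ono, \emph{Algebro-geometric semistability of polarized toric manifolds}, Asian J. Math. \textbf{17} (2013), 609--616.

\bibitem{RT07} J. Ross and R. Thomas, \emph{A study of the Hilbert--Mumford criterion for the stability of projective varieties}, J. Algebraic Geom. \textbf{16} (2007), 201--255.

\bibitem{Sz07} G. Sz\'ekelyhidi, \emph{Extremal metrics and K-stability}, Bull. London Math. Soc. \textbf{39} (2007), 76--84.

\bibitem{Sz08} G. Sz\'ekelyhidi, \emph{Optimal test-configurations for toric varieties}, J. Differential Geom. \textbf{80} (2008), 501--523.

\bibitem{TZ26} G. Tian and K. Zhang, \emph{On the geometry of K-semistable manifolds}, arXiv:2612.01921.

\bibitem{Tr26} A. Trusiani, \emph{A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations}, with an appendix by S. Boucksom, arXiv:2605.30063.

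\bibitem{Xia21} M. Xia, \emph{On sharp lower bounds for Calabi-type functionals and destabilizing properties of gradient flows}, Anal. PDE \textbf{14} (2021), 1951--1976.

\bibitem{Yao25} Y. Yao, \emph{The maximal destabilizers for Chow and K-stability}, arXiv:2511.16401.

\bibitem{YZ19} N. Yotsutani and B. Zhou, \emph{Relative algebro-geometric stabilities of toric manifolds}, Tohoku Math. J. \textbf{71} (2019), 495--524; corrigenda, \textbf{75} (2023).

\bibitem{Zh21} Z. Zhuang, \emph{Equivariant K-stability and optimal destabilizing centers}, Invent. Math. \textbf{226} (2021), 195--223.

\end{thebibliography}
\end{document}
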